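\documentclass[leqno]{article}
\usepackage{amssymb,amsfonts,amsmath}

\newcommand{\gon}{\operatorname{gon}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{Tropical period matrices and the gonality of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We bound the gonality of the curves on a totally degenerate abelian variety from below by a combinatorial invariant of its tropical period matrix. It follows that, in every characteristic, all curves on the generic principally polarized abelian variety of dimension $g$ have gonality at least $(2g+2)/3$. In positive characteristic, only hyperelliptic curves had been ruled out. We also show that linear bounds do not require many moduli: they hold for suitable abelian varieties over the algebraic closure of $\QQ(s,t)$, or of $\FF_p(s,t,u)$.
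\end{abstract}

\section{Introduction}

Every abelian variety contains curves, and one can measure its complexity by asking how simple these curves can be. Let $A$ be a non-zero abelian variety over an algebraically closed field. Its \emph{gonality} $\gon(A)$ is the least $k$ for which some smooth projective curve admits both a non-constant morphism to $A$ and a morphism of degree $k$ to $\mathbb{P}^1$. Since curves can be translated, this is the covering gonality of \cite{BDELU}. It is at least $2$, it is invariant under isogeny, and it bounds the degree of irrationality from below.

Abelian varieties of dimension at most two have gonality $2$. In higher dimension the typical behavior is different. Call a principally polarized abelian variety \emph{generic} if its moduli point lies over the generic point of $\mathcal{A}_g$ over the prime field. Over an uncountable field, a very general one is generic.

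\begin{theorem}[Pirola, 1989; Oort--de Jong, 1996] \label{pirola}
A generic principally polarized abelian variety of dimension at least $3$ has gonality at least $3$.
\end{theorem}

\noindent \textsc{Proof.} See \cite{Pirola} for characteristic $0$, and \cite{OdJ} in general. \hfill $\blacksquare$\\

In characteristic $0$, Alzati and Pirola \cite{AP} went on to exclude trigonal curves from dimension $4$ onwards. Eventually all gonalities were treated.

\begin{theorem}[Voisin, 2018; Martin, 2020] \label{voisin}
Let $k \geq 3$. In characteristic $0$, a generic principally polarized abelian variety of dimension at least $2k-2$ has gonality at least $k+1$.
\end{theorem}

\noindent \textsc{Proof.} Voisin \cite{Voisin} showed that the gonality tends to infinity, answering a question from \cite{BDELU}. The linear bound is due to Martin \cite{Martin}. See \cite{CM} for a survey. \hfill $\blacksquare$\\

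Theorem~\ref{voisin} is restricted in two ways. Its proof uses Mumford's method of pulling back holomorphic forms along families of zero-cycles, which requires characteristic $0$. As far as we know, nothing beyond Theorem~\ref{pirola} was available in characteristic $p$. Moreover, it only gives examples over fields of transcendence degree at least $g(g+1)/2$. One cannot simply specialize to a smaller field. The curves involved have unbounded genus, so the exceptional locus is a countable union of subvarieties, and it might contain all points over a given countable field. Indeed, no abelian variety of gonality greater than $2$ is known over $\overline{\QQ}$ or $\overline{\FF}_p$; see \cite{BT,OdJ} for this circle of questions.

We remove the first restriction, and we replace the growing transcendence degree by an absolute constant.

\begin{theorem} \label{generic}
In every characteristic, a generic principally polarized abelian variety of dimension $g \geq 2$ has gonality at least $(2g+2)/3$.
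\end{theorem}

\begin{theorem} \label{small}
Let $\Omega$ be an algebraically closed field of transcendence degree at least $2$ over $\QQ$, or at least $3$ over $\FF_p$. For every $g \geq 1$ there is a principally polarized abelian variety $A$ of dimension $g$ over $\Omega$ with $\gon(A) > g/18$. There is also one of dimension $3$ with $\gon(A) \geq 3$. These bounds persist over every algebraically closed extension of $\Omega$.
\end{theorem}

Over $\mathbb{C}$ we claim no improvement for generic abelian varieties: Martin's work gives $2g/3+1$ for $g \geq 4$. Our method does give new complex results for families with few moduli, such as the following.

\begin{theorem} \label{rm}
Let $F$ be a totally real number field of degree $g \geq 2$. A very general complex abelian variety of dimension $g$ with real multiplication by $F$ has gonality at least $g/2+1$.
\end{theorem}

The proofs pass from a curve to its dual graph. Bounding the gonality of a curve in this way goes back to Baker \cite{Baker}, and the use of harmonic morphisms for this purpose to Cornelissen, Kato and Kool \cite{CKK}. That small gonality forces a decomposition of the graph along small separators is due to van Dobben de Bruyn and Gijswijt \cite{vDG}. In our situation the curve, and hence the graph, is unknown. We therefore transfer the decomposition to the period matrix of $A$, where it can be obstructed by linear algebra. The resulting invariant is modeled on the branchwidth of Robertson and Seymour \cite{RS}, and the obstructions on their tangles.

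The closest earlier uses of degenerate abelian varieties that we know of concern cohomology classes. Period matrices with independent entries appear in Kontsevich's approach to the Hodge conjecture, see \cite{Zharkov}. The dual graphs of curves on degenerating abelian varieties are used in \cite{EGFS,ES} to constrain the classes of these curves.

Here is the plan of the paper.

In Section~\ref{degenerate}, we recall totally degenerate abelian varieties and discuss their fields of definition.

In Section~\ref{width}, we define the width of a tropical period matrix and show that it bounds the gonality from below.

In Sections~\ref{independent}, \ref{realmult} and \ref{three}, we estimate the width for three kinds of matrices, which proves Theorems~\ref{generic}, \ref{rm} and \ref{small}, respectively.

In Section~\ref{limits}, we show that the width cannot give more than $\lceil 2g/3 \rceil + 1$, and that it gives nothing over the fields left out of Theorem~\ref{small}. Those fields, which include $\overline{\QQ}$, remain open.

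\section{Totally degenerate abelian varieties} \label{degenerate}

Throughout, $K$ is an algebraically closed field that is complete for a non-trivial valuation $\val : K^* \to \RR$. The characteristics of $K$ and of its residue field are arbitrary.

Let $q = (q_{ij})$ be a symmetric $g \times g$ matrix with entries in $K^*$, such that $Q = (\val q_{ij})$ is positive definite. The columns of $q$ generate a lattice $\Lambda$ in the torus $T = \mathbb{G}_m^g$, and $T^{\an}/\Lambda$ is the analytification of a principally polarized abelian variety $A(q)$. The varieties $A(q)$ are called \emph{totally degenerate}. They are the principally polarized abelian varieties whose semi-abelian reduction is a torus. The matrix $Q$ is the \emph{tropical period matrix}, and it is determined up to a change of basis of $\ZZ^g$. Uniformization commutes with extensions of complete fields. For all this see \cite{BL} and \cite[Section~4]{BR}.

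We identify $\ZZ^g$ both with $\Lambda$ and with the character lattice of $T$, and we view $Q$ as a real-valued bilinear form on $V = \QQ^g$. Thus $Q(\zeta,\xi)$ is the valuation of the character $\chi^\xi$ at the period $\zeta$.

\begin{lemma} \label{fields}
Let $A_0$ be a principally polarized abelian variety over an algebraically closed subfield $K_0 \subset K$. Suppose that $A_0 \otimes K$ is totally degenerate, with tropical period matrix $Q$.
\begin{itemize}
\item[(a)] If $\val$ is trivial on the prime field, then the transcendence degree of $K_0$ is at least the dimension of the $\QQ$-span of the entries of $Q$.
\item[(b)] Every algebraically closed extension $\Omega$ of $K_0$ embeds in a complete algebraically closed field over which $A_0$ is totally degenerate, with tropical period matrix $Q$.
\end{itemize}
\end{lemma}

\noindent \textsc{Proof.} The valuation is non-trivial on $K_0$, since otherwise $A_0 \otimes K$ would have good reduction. As uniformization commutes with field extensions, $A_0$ is already totally degenerate over the completion of $K_0$, with the same matrix $Q$. Hence the entries of $Q$ lie in $\val(K_0^*)$. Elements with $\QQ$-linearly independent valuations are algebraically independent over a trivially valued subfield, which gives (a). For (b), extend $\val|_{K_0}$ to a real valuation on $\Omega$ and take the completion. \hfill $\blacksquare$

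\begin{lemma} \label{descent}
Let $K_0 \subset K$ be a dense algebraically closed subfield, and let $A$ be totally degenerate over $K$. Then there is a principally polarized abelian variety $A_0$ over $K_0$ such that $A_0 \otimes K$ is totally degenerate, with the same tropical period matrix as $A$.
\end{lemma}

\noindent \textsc{Proof.} We use a smooth toroidal compactification $\overline{\mathcal{A}}_g$, as in \cite[Theorem~IV.5.7]{FC}. This is a smooth proper stack over $\ZZ$ whose boundary is a relative normal crossings divisor, and the universal abelian scheme extends to a semi-abelian scheme over it. Consider a point where the fiber is a torus, and let $y_1, \dots, y_r$ be local equations for the branches of the boundary. Over the completed local ring, the family is given by Mumford's construction, with periods
\[ q_{ij} = (\text{unit}) \cdot \prod_{a=1}^r y_a^{\rho_a(i,j)} \]
for certain symmetric integer matrices $\rho_1, \dots, \rho_r$.

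Let $R$ be the valuation ring of $K$. By properness, $A$ defines an $R$-point $x$ of $\overline{\mathcal{A}}_g$, whose reduction is a point as above. Since $R$ is strictly henselian, $x$ lifts to an \'etale chart $U$. We may assume that $y_1, \dots, y_r$ are among the coordinates of an \'etale map from $U$ to an affine space over $\ZZ$. Every $R$-point of $U$ with the same reduction as $x$, and at which no $y_a$ vanishes, defines a totally degenerate abelian variety with tropical period matrix $\sum_a \val(y_a) \rho_a$.

Now replace the coordinates of $x$ by elements of $K_0$, so close that their reductions and the values $\val(y_a)$ do not change. By Hensel's lemma, the new coordinates belong to an $R$-point of $U$ with the same reduction as $x$. Its generic point is algebraic over $K_0$, so it is a $K_0$-point. This is the required $A_0$. \hfill $\blacksquare$

\section{The width as a lower bound} \label{width}

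By a \emph{form} we mean a symmetric $\QQ$-bilinear map $V \times V \to \RR$. A form is \emph{elementary} if it equals $\ell \cdot v \otimes v$ with $\ell \in \RR$ and $v \in V^*$; this includes the zero form.

Fix a positive definite form $Q$. For a form $P$, let $W(P)$ be the subspace of those $\xi \in V$ for which there is a vector $L_P \xi \in V$ with
\begin{equation} \label{defL}
P(\xi,\eta) = Q(L_P\xi,\eta) \quad \text{for all } \eta \in V.
\end{equation}
Such a vector is unique, so $L_P : W(P) \to V$ is a linear map. Note that $L_P\xi$ is required to be \emph{rational}. Since $P$ is symmetric,
\begin{equation} \label{symm}
Q(L_P\xi,\eta) = Q(\xi,L_P\eta) \quad \text{for all } \xi,\eta \in W(P).
\end{equation}
The codimension of $W(P)$ in $V$ is the \emph{defect} $\delta(P)$. If $P = \ell \cdot v \otimes v$, then $W(P)$ contains $\ker v$ and $L_P$ vanishes there, so $\delta(P) \leq 1$.

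For $k \geq 2$, let $\mathcal{C}_k$ be the smallest set of forms that contains the elementary ones and satisfies
\[ P_1, P_2 \in \mathcal{C}_k, \ \ \delta(P_1+P_2) \leq k-1 \quad \Longrightarrow \quad P_1 + P_2 \in \mathcal{C}_k. \]
The \emph{width} $w(Q)$ is the least $k \geq 2$ for which $\mathcal{C}_k$ contains a non-zero form of defect $0$. It does not depend on the basis of $V$.

\begin{theorem} \label{main}
If $A$ is a totally degenerate abelian variety over $K$ with tropical period matrix $Q$, then $\gon(A) \geq w(Q)$.
\end{theorem}

\noindent \textsc{Proof.} Let $f : C \to A$ be non-constant, and let $\pi : C \to \mathbb{P}^1$ have degree $k$. Then $k \geq 2$. We must find a non-zero form of defect $0$ in $\mathcal{C}_k$.

\emph{The graph.} By \cite[Theorem~A]{ABBR}, there is a skeleton $\Theta$ of $\mathbb{P}^1$ such that $\Gamma = \pi^{-1}(\Theta)$ is a skeleton of $C$, and $\pi : \Gamma \to \Theta$ is a finite harmonic morphism of metric graphs. Here $\Theta$ is a tree, and each of its points has at most $k$ preimages. Choose vertex sets such that every edge of $\Gamma$ maps homeomorphically onto an edge of $\Theta$. Let $E$ be the set of edges of $\Gamma$, orient them, and write $\ell(e) > 0$ for their lengths. On $H = H_1(\Gamma,\ZZ) \subset \ZZ^E$ we have the pairing
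\[ \langle \gamma, \gamma' \rangle = \sum_{e \in E} \ell(e) \gamma_e \gamma'_e. \]

\emph{The periods.} Let $J$ be the Jacobian of $C$. We recall its uniformization from \cite[Theorem~1.3 and Section~4]{BR}. One has $J^{\an} = G^{\an}/H$, where $G$ is an extension of an abelian variety $B$ by a torus $T_J$ with character lattice $H$. The group $G(K)$ is generated by $T_J(K)$ and a bounded subgroup $G_0(K)$. Let $\trop : G(K) \to \operatorname{Hom}(H,\RR)$ be the homomorphism that vanishes on $G_0(K)$ and is given on $T_J(K)$ by the valuations of the characters. Then $\trop(\gamma)(\gamma') = \langle \gamma,\gamma' \rangle$ for all $\gamma,\gamma' \in H$.

The non-zero homomorphism $J \to A$ induced by $f$ lifts to a homomorphism of universal covers $\Phi : G^{\an} \to T^{\an}$. It restricts to a map of period lattices $\lambda : H \to \ZZ^g$, and to a map of tori $T_J \to T$. Let $v : \ZZ^g \to H$ be the corresponding map on characters. We have $v \neq 0$, since otherwise $\Phi$ would factor through the proper space $B^{\an}$ and be constant.

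For $\eta \in \ZZ^g$, the homomorphism $\val \circ \chi^\eta \circ \Phi$ vanishes on the bounded group $G_0(K)$. It therefore equals $\trop(\cdot)(v(\eta))$ on all of $G(K)$. Evaluating on $H$ and extending linearly, we find
\begin{equation} \label{monodromy}
\langle \gamma, v(\eta) \rangle = Q(\lambda(\gamma),\eta) \quad \text{for all } \gamma \in H_1(\Gamma,\QQ), \ \eta \in V.
\end{equation}

\emph{The form of a set of edges.} Let $v_e \in V^*$ be the coefficient of $e$ in $v$. For $S \subset E$, put
\[ P_S = \sum_{e \in S} \ell(e) \cdot v_e \otimes v_e, \]
and let $\partial S$ be the set of vertices that meet both an edge in $S$ and an edge outside $S$.

For $\xi \in V$, consider the chain $\gamma = \sum_{e \in S} v_e(\xi) e$. Since $v(\xi)$ is a cycle, the boundary of $\gamma$ is supported on $\partial S$, and it has degree $0$. So $\gamma$ is a cycle for all $\xi$ in a subspace of codimension at most $\max\{|\partial S|-1,0\}$. For such $\xi$, formula (\ref{monodromy}) reads $P_S(\xi,\eta) = Q(\lambda(\gamma),\eta)$, so that $\xi \in W(P_S)$. Hence
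\begin{equation} \label{defect}
\delta(P_S) \leq \max\{|\partial S|-1,0\}.
\end{equation}
In particular $P_E$ has defect $0$. It is non-zero because $v \neq 0$ and all lengths are positive. It remains to show that $P_E \in \mathcal{C}_k$.

\emph{Assembling the graph.} Choose a root of $\Theta$. For a vertex $t$, let $S_t$ be the set of edges of $\Gamma$ lying over the subtree spanned by $t$ and its descendants. We prove that $P_{S_t} \in \mathcal{C}_k$ by induction. If $t$ has no children, then $S_t$ is empty.

Let $t'$ be a child of $t$, and let $e_1, \dots, e_j$ be the edges of $\Gamma$ over the edge $tt'$. Then $j \leq k$. A boundary vertex of $S_{t'} \cup \{e_1, \dots, e_i\}$ is either the endpoint over $t$ of one of $e_1, \dots, e_i$, or the endpoint over $t'$ of one of $e_{i+1}, \dots, e_j$. So there are at most $k$ boundary vertices. By (\ref{defect}) we can add these edges one at a time, and the form of $S_{t'} \cup \{e_1, \dots, e_j\}$ lies in $\mathcal{C}_k$.

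The set $S_t$ is the disjoint union of these enlarged sets, taken over all children of $t$. Every partial union has its boundary in $\pi^{-1}(t)$, which has at most $k$ points. By (\ref{defect}) again, $P_{S_t} \in \mathcal{C}_k$. Taking $t$ to be the root completes the proof. \hfill $\blacksquare$\\

All our lower bounds for the width come from the following observation.

\begin{lemma} \label{tangle}
Let $k \geq 2$. Suppose that each form $P$ of defect at most $k-1$ is assigned an element $c(P)$ of some abelian group, such that
\begin{itemize}
\item[(i)] $c(P) = 0$ if $P$ is elementary;
\item[(ii)] $c(P_1+P_2) = c(P_1) + c(P_2)$ whenever all three terms are defined;
\item[(iii)] $c(P) \neq 0$ if $P$ is non-zero and has defect $0$.
\end{itemize}
Then $w(Q) > k$.
\end{lemma}

\noindent \textsc{Proof.} By (i) and (ii), $c$ vanishes on $\mathcal{C}_k$, which contains $\mathcal{C}_{k'}$ for all $k' \leq k$. Now use (iii). \hfill $\blacksquare$

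\section{Matrices with independent entries} \label{independent}

\begin{lemma} \label{genericwidth}
Let $g \geq 2$. If the entries $Q_{ij}$ with $i \leq j$ are linearly independent over $\QQ$, then $w(Q) \geq (2g+2)/3$.
\end{lemma}

\noindent \textsc{Proof.} The hypothesis says that $Q : \operatorname{Sym}^2 V \to \RR$ is injective. Let $k \geq 2$ satisfy $3k \leq 2g+1$. We apply Lemma~\ref{tangle}.

If $\delta(P) \leq k-1$, then $\dim W(P) \geq (g+2)/3 > 1$. By (\ref{symm}) we have $(L_P\xi) \cdot \eta = \xi \cdot (L_P\eta)$ in the polynomial ring $\operatorname{Sym} V$, for all $\xi,\eta \in W(P)$. When $\xi$ and $\eta$ are independent, unique factorization shows that they are eigenvectors of $L_P$ with the same eigenvalue. So $L_P$ is multiplication by a scalar $c(P) \in \QQ$. Conditions (i) and (iii) are clear.

For (ii), put $P_3 = -(P_1+P_2)$, and write $W_i = W(P_i)$ and $B_i = P_i - c(P_i)Q$. Then $B_i$ vanishes on $W_i \times V$, and
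\[ B_1 + B_2 + B_3 = -cQ, \quad \text{where } c = c(P_1) + c(P_2) + c(P_3). \]
We must show that $c = 0$. Suppose not.

First, the $W_i$ have pairwise intersection $0$. Indeed, suppose for instance that $0 \neq \xi \in W_1 \cap W_2$, and take $0 \neq \eta \in W_3$. Then every $B_i$ vanishes at $(\xi,\eta)$. So $Q(\xi,\eta) = 0$, contradicting injectivity.

Next, the dimensions of the $W_i$ add up to at least $g+2$. So the kernel of the sum map $W_1 \oplus W_2 \oplus W_3 \to V$ contains two independent triples $(\xi_1,\xi_2,\xi_3)$ and $(\eta_1,\eta_2,\eta_3)$. By the previous paragraph, this kernel projects injectively to each $W_i$. Thus $\xi_1,\eta_1$ are independent and $\xi_2 \neq 0$. We compute
\[ -cQ(\xi_1,\eta_2) = B_3(\xi_1,\eta_2) = B_3(\xi_1,-\eta_1-\eta_3) = -B_3(\xi_1,\eta_1). \]
The right-hand side is unchanged if we swap the two triples. Hence $Q(\xi_1,\eta_2) = Q(\eta_1,\xi_2)$, and so $\xi_1\eta_2 = \eta_1\xi_2$ in $\operatorname{Sym} V$. Since $\xi_1$ does not divide $\eta_1$, it divides $\xi_2$. But then $0 \neq \xi_2 \in W_1 \cap W_2$, a contradiction. \hfill $\blacksquare$\\

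\noindent \textsc{Proof of Theorem~\ref{generic}.} Choose a positive definite $Q$ as in Lemma~\ref{genericwidth}. Adjoin indeterminates $q_{ij} = q_{ji}$ to the prime field, and take the monomial valuation that is trivial on the prime field and has $\val q_{ij} = Q_{ij}$. Let $K$ be the completed algebraic closure.

The variety $A(q)$ descends to a principally polarized abelian variety $A_0$ over the algebraic closure $K_0 \subset K$ of the residue field of its moduli point. By Lemma~\ref{fields}(a), $K_0$ has transcendence degree at least $g(g+1)/2$. Over the prime field, $\mathcal{A}_g$ is irreducible of this dimension \cite[Chapter~IV]{FC}, so $A_0$ is generic.

It follows that any generic principally polarized abelian variety in this characteristic has the form $A_0 \otimes \Omega$, for an algebraically closed extension $\Omega$ of $K_0$. The gonality cannot increase under a field extension. So Lemma~\ref{fields}(b), Theorem~\ref{main} and Lemma~\ref{genericwidth} give the result. \hfill $\blacksquare$

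\section{Real multiplication} \label{realmult}

\begin{lemma} \label{rmwidth}
Identify $V$ with a number field $F$ of degree $g \geq 2$. Suppose that $Q(\xi,\eta) = \varphi(\xi\eta)$ for an injective $\QQ$-linear map $\varphi : F \to \RR$. Then $w(Q) \geq g/2+1$.
\end{lemma}

\noindent \textsc{Proof.} Let $k \geq 2$ satisfy $2(k-1) < g$. If $\delta(P) \leq k-1$, then $W(P) \neq 0$, and (\ref{symm}) gives $(L_P\xi)\eta = \xi(L_P\eta)$ in $F$. So $L_P$ is multiplication by an element $c(P) \in F$. Conditions (i) and (iii) of Lemma~\ref{tangle} are clear. For (ii), note that $W(P_1) \cap W(P_2) \neq 0$, and that $L_{P_1+P_2} = L_{P_1} + L_{P_2}$ on this intersection. \hfill $\blacksquare$\\

\noindent \textsc{Proof of Theorem~\ref{rm}.} Let $\omega_1, \dots, \omega_g$ be a basis of the ring of integers $\mathcal{O}_F$. Choose an injective $\varphi$ so close to $\operatorname{Tr}_{F/\QQ}$ that $Q(\xi,\eta) = \varphi(\xi\eta)$ is positive definite. Choose $K$ of characteristic $0$, with $\val$ trivial on $\QQ$, and a homomorphism $u : \mathcal{O}_F \to K^*$ with $\val \circ\, u = \varphi$. Put $q_{ij} = u(\omega_i\omega_j)$.

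The ring $\mathcal{O}_F$ acts on $T = \operatorname{Hom}(\mathcal{O}_F,\mathbb{G}_m)$ and preserves $\Lambda$. So it acts on $A(q)$, compatibly with the polarization. This gives a $K$-point of a Hilbert modular variety, which has dimension $g$. By Lemma~\ref{fields}(a), it is a generic point of a component.

As in the previous section, a very general complex member of this component therefore has gonality at least $w(Q) \geq g/2+1$. All Hilbert modular families for $F$ are uniformized by the same product of upper half planes, and members over the same point are isogenous. So the bound holds for each of these families. \hfill $\blacksquare$\\

\noindent \textbf{Example.} Let $F = \QQ(\theta)$ with $\theta = 2\cos(2\pi/7)$. Then $\theta^3 = 1 + 2\theta - \theta^2$ and $\theta^4 = -1 - \theta + 3\theta^2$, and the traces of $1,\theta,\theta^2$ are $3,-1,5$. Let $a,b,c \in K^*$ have $\QQ$-linearly independent valuations, sufficiently close to $3,-1,5$. In the basis $1,\theta,\theta^2$, the above construction gives
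\[ q = \begin{pmatrix} a & b & c \\ b & c & ab^2/c \\ c & ab^2/c & c^3/(ab) \end{pmatrix}. \]
By Lemma~\ref{rmwidth} its tropical period matrix has width at least $3$. So in any characteristic, the threefold $A(q)$ contains no elliptic or hyperelliptic curve.

\section{Matrices with three parameters} \label{three}

When $Q$ depends on few parameters, $L_P$ need no longer be a scalar. We arrange instead that it is close to a scalar in the sense of rank.

\begin{lemma} \label{pair}
Let $g \geq 36$ and $k = \lfloor g/18 \rfloor$. There are symmetric $g \times g$ integer matrices $X,Y$ such that
\begin{itemize}
\item[(a)] the only subspaces of $\RR^g$ that are invariant under both $X$ and $Y$ are $0$ and $\RR^g$;
\item[(b)] every real symmetric matrix $M$ for which $XM-MX$ and $YM-MY$ have rank at most $2(k-1)$ has an eigenvalue of multiplicity greater than $2g/3$.
\end{itemize}
\end{lemma}

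\noindent \textsc{Proof.} Put $N = g(g+1)/2$. The pairs of real symmetric matrices that violate (a) or (b) form a semi-algebraic subset of $\RR^{2N}$. It suffices to show that this subset has dimension less than $2N$. Its Zariski closure is then a proper subvariety, which cannot contain $\ZZ^{2N}$.

A symmetric matrix preserves a given subspace of dimension $d$ if and only if it satisfies $d(g-d)$ independent linear conditions. So the pairs with a common invariant subspace of dimension $0 < d < g$ form a set of dimension at most $2N - d(g-d)$.

For (b), fix multiplicities $m_1, \dots, m_s \leq 2g/3$ with sum $g$, and let $m$ be the largest. If $m \geq g/2$, then $\sum m_i^2 \leq m^2 + (g-m)^2 \leq 5g^2/9$. Otherwise $\sum m_i^2 \leq g^2/2$. In both cases
\[ n := \sum_{i<j} m_im_j \geq \frac{2g^2}{9}. \]
The symmetric matrices $M$ with these eigenvalue multiplicities form a set of dimension $n+s$.

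For fixed $M$, the linear map $X \mapsto XM-MX$ on symmetric matrices has a kernel of dimension $N-n$, and its values are skew. A skew matrix of rank at most $2(k-1)$ is a sum of $k-1$ matrices $xy^{\mathsf T} - yx^{\mathsf T}$, so such matrices form a set of dimension at most $2g(k-1)$. Hence the pairs $(X,Y)$ that violate (b) for some $M$ with these multiplicities form a set of dimension at most
\[ (n+s) + 2\bigl(N - n + 2g(k-1)\bigr) \leq 2N - \frac{2g^2}{9} + g + 4g\Bigl(\frac{g}{18}-1\Bigr) = 2N-3g. \]
There are finitely many choices of multiplicities, so we are done. \hfill $\blacksquare$

\begin{lemma} \label{threewidth}
Let $X,Y$ be as in Lemma~\ref{pair}. Let $t_0,t_1,t_2 \in \RR$ be linearly independent over $\QQ$, and suppose that $Q = t_0I + t_1X + t_2Y$ is positive definite. Then $w(Q) > g/18$.
\end{lemma}

\noindent \textsc{Proof.} Choose $\QQ$-linear maps $\psi_0,\psi_1,\psi_2 : \RR \to \QQ$ with $\psi_j(t_j) = 1$ and $\psi_j(t_i) = 0$ for $i \neq j$. For a form $P$, let $M_j(P)$ be the rational symmetric matrix of $\psi_j \circ P$. It is additive in $P$. Applying the $\psi_j$ to (\ref{defL}), we find for $\xi \in W(P)$ that
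\[ M_0\xi = L_P\xi, \qquad M_1\xi = XL_P\xi, \qquad M_2\xi = YL_P\xi. \]
So $Z = M_1 - XM_0$ vanishes on $W(P)$. Therefore $XM_0 - M_0X = Z^{\mathsf T} - Z$ has rank at most $2\delta(P)$. The same holds with $Y$ in place of $X$.

Let $k = \lfloor g/18 \rfloor$. If $\delta(P) \leq k-1$, then Lemma~\ref{pair}(b) shows that $M_0(P)$ has an eigenvalue of multiplicity greater than $2g/3$. It is unique, and we call it $c(P)$. We check the conditions of Lemma~\ref{tangle}.

If $P$ is elementary, then $M_0(P)$ has rank at most $1$, which gives (i). Three subspaces of codimension less than $g/3$ have a non-zero vector in common. Applied to the large eigenspaces of $M_0(P_1)$, $M_0(P_2)$ and $M_0(P_1+P_2)$, this gives (ii).

Finally, let $P$ be non-zero of defect $0$. Then $M_0(P) = L_P$ is non-zero and commutes with $X$ and $Y$. Its kernel is invariant under both, so it is $0$ by Lemma~\ref{pair}(a). This gives (iii). We conclude that $w(Q) \geq k+1 > g/18$. \hfill $\blacksquare$\\

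\noindent \textsc{Proof of Theorem~\ref{small}.} Choose real numbers $\alpha,\beta$ such that $1,\alpha,\beta$ are linearly independent over $\QQ$. In characteristic $0$, let $K_0$ be the algebraic closure of $\QQ(s,t)$, and let $u$ be any prime number. In characteristic $p$, let $K_0$ be the algebraic closure of $\FF_p(s,t,u)$. In both cases $K_0$ embeds in $\Omega$, and it carries a real valuation with
\[ \val u = 1, \qquad \val s = \alpha, \qquad \val t = \beta. \]
Let $K$ be its completion.

For $g < 36$ the bound $\gon(A) > g/18$ is trivial. For $g \geq 36$, take $X,Y$ as in Lemma~\ref{pair}, and an integer $h$ so large that $Q = hI + \alpha X + \beta Y$ is positive definite. This is the tropical period matrix of $A(q)$, where
\[ q_{ii} = u^h s^{X_{ii}} t^{Y_{ii}}, \qquad q_{ij} = s^{X_{ij}} t^{Y_{ij}} \quad (i \neq j). \]
Lemma~\ref{descent} provides a principally polarized $A_0$ over $K_0$ with the same matrix. By Lemma~\ref{fields}(b), Theorem~\ref{main} and Lemma~\ref{threewidth}, it has gonality greater than $g/18$ over every algebraically closed extension of $K_0$.

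For the threefold, argue in the same way with the example of Section~\ref{realmult}. One can take $a,b,c \in K_0^*$ of valuations $3$, $-1+\varepsilon\alpha$ and $5+\varepsilon\beta$, for a small rational number $\varepsilon > 0$. \hfill $\blacksquare$

\section{The limits of the width} \label{limits}

We end with two upper bounds, which show that Theorem~\ref{main} has been used close to its full strength.

\begin{theorem} \label{upper}
Every positive definite form $Q$ satisfies $w(Q) \leq \lceil 2g/3 \rceil + 1$. If the entries of $Q$ span a $\QQ$-vector space of dimension at most $2$, then $w(Q) = 2$.
\end{theorem}

\noindent \textsc{Proof.} Put $k = \lceil 2g/3 \rceil + 1$. Split the coordinates into three blocks of size at least $\lfloor g/3 \rfloor$. Each monomial of $Q$ avoids one of the blocks. So $Q = B_1+B_2+B_3$, where $B_i$ is a sum of elementary forms that do not involve the $i$th block. All partial sums of $B_i$ have defect at most $k-1$, and so does $B_1+B_2 = Q - B_3$. Hence $Q \in \mathcal{C}_k$, which proves the first claim.

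For the second, write $Q = t_0Q_0 + t_1Q_1$ with $Q_0,Q_1$ rational. Positive definiteness is an open condition, so we may take $Q_0$ positive definite. Let $X = Q_0^{-1}Q_1$, and choose $0 \neq \xi \in V$. Orthogonalize $\xi, X\xi, X^2\xi, \dots$ with respect to $Q_0$, and add a basis of the orthogonal complement of their span. In the resulting rational basis, $Q$ is block diagonal and its first block is tridiagonal. That block can be written as
\[ a_1x_1^2 + b_1(x_1+x_2)^2 + a_2x_2^2 + \dots + b_{m-1}(x_{m-1}+x_m)^2 + a_mx_m^2 \]
with real coefficients.

Let $P$ be a partial sum, with the terms in this order. All but at most one of the basis vectors $e$ satisfy $P(e,\cdot) = Q(e,\cdot)$ or $P(e,\cdot) = 0$, so $\delta(P) \leq 1$. The full sum is non-zero and has defect $0$. Hence $w(Q) = 2$. \hfill $\blacksquare$\\

If an algebraically closed field is too small for Theorem~\ref{small}, then the value group of each of its valuations has rational rank at most $2$. So by Theorem~\ref{upper}, three parameters are exactly what our method needs. Whether abelian varieties of gonality greater than $2$ exist over the smaller fields, such as $\overline{\QQ}$ and $\overline{\FF_p(t)}$, is not decided here.

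\end{document}
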